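\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[scale={0.74,0.78}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tasep}{\mathsf{TASEP}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Time-inhomogeneous rates and fractional KPZ fixed points]{Exclusion processes with time-inhomogeneous rates\\ and fractional KPZ fixed points}
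\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simple exclusion process whose right and left jump rates are arbitrary functions of time, so that the drift may change sign on all scales. We bound its stationary fluctuations in terms of the $p$-variation of the integrated drift, for $p<4/3$, and show that the threshold $4/3$ cannot be raised. We then prove that compositions of the KPZ fixed point and its reflection, taken along the increments of any continuous path of finite $p$-variation, converge to a Markov process that preserves Brownian motion. When the path is a fractional Brownian motion with Hurst index $H>3/4$, the limit is a non-Gaussian, self-similar growth process with dynamical exponent $3/(2H)$. This gives a scaling limit for every exponent between the KPZ value $3/2$ and the Edwards--Wilkinson value $2$. For TASEP in a fractional Gaussian field, we show that the growth exponent is $\max\{H/3,1/4\}$.
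\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and literature}

The KPZ fixed point is the Markov process expected to describe one-dimensional random growth when height, space and time are rescaled in the proportions 1:2:3. It was constructed in~\cite{MQR21} from the totally asymmetric simple exclusion process ($\tasep$), by writing the transition probabilities through random walk hitting times. It has a variational description in terms of the directed landscape~\cite{DOV22,NQR20,DV21}, and it is also the limit of the partially asymmetric process~\cite{ACH24}.

Bisi, Liao, Saenz and Zygouras~\cite{BLSZ23} extended the hitting time formula to $\tasep$ with rates depending on the particle and on time; see also~\cite{MR23}. They proposed to use systems with variable rates to build new relatives of the KPZ fixed point. Here we construct such processes from time-dependent rates.

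In continuous time, a time-dependent rate of jumping to the right is only a change of clock. New behavior appears when the \emph{direction} of the jumps varies. The large scale equation is then, formally,
\begin{equation}\label{eq:formal}
d\fh=\tfrac14(\partial_x\fh)^2\,dX(t)+\text{vanishing viscosity and noise},
\end{equation}
where the integrated drift $X$ need not have bounded variation. Growth with time-dependent coefficients of one sign has been studied in physics~\cite{HAG93,BLR20}. Without noise, \eqref{eq:formal} belongs to the Lions--Souganidis theory~\cite{Sou19}, in which every continuous $X$ is admissible because oscillations of $X$ largely cancel~\cite{GGLS20}. With noise, each oscillation brings in fresh randomness. The solution alternates suprema and infima, so it is not a last passage time, and we know of no exact formula for it.

The closest earlier work is that of Gr\"afner, Gubinelli and Perkowski~\cite{GGP26}, who treat $X(t)=t$. They construct the stationary KPZ fixed point by comparing different viscosities. They also show that the Edwards--Wilkinson generator reappears at order $t^{4/3}$ in the short time expansion of its semigroup. This suggests that oscillations of sizes $a_i$ act as a viscosity of order $\sum_i|a_i|^{4/3}$, and explains the threshold in our theorems.

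\subsection{Our result and approach}

Let $\cL$ be the directed landscape. For $a>0$, let $P_a$ and $P_{-a}$ be the transition kernels of the random maps
\begin{equation}\label{eq:supinf}
\fh\mapsto\sup_y\{\fh(y)+\cL(y,0;\cdot,a)\},\qquad
\fh\mapsto\inf_y\{\fh(y)-\cL(y,0;\cdot,a)\},
\end{equation}
and let $P_0$ be the identity. The first map is the KPZ fixed point and the second is its reflection. Let $B$ be a two-sided Brownian motion with $\Var B(x)=2|x|$.

For a piecewise linear path $X$, let $\fh^X$ be the Markov process started from $B$ whose kernel between two times $s<t$ of the same linear piece is $P_{X(t)-X(s)}$. For a general path $X$ and a partition $\pi$, let $X^\pi$ be the linear interpolation of $X$ along $\pi$. The $p$-variation of $X$ is
\[
\|X\|_{p,[s,t]}:=\sup_{s=t_0<\dots<t_k=t}\Big(\sum_i|X(t_i)-X(t_{i-1})|^p\Big)^{1/p}.
\]

\begin{theorem}[The KPZ fixed point driven by a rough signal]\label{thm:main}
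Let $1\le p<4/3$ and let $X\colon[0,1]\to\R$ be continuous with finite $p$-variation. As the mesh of $\pi$ tends to zero, $\fh^{X^\pi}$ converges in law in $C([0,1]\times\R)$ to a process $\fh^X$ whose law depends only on $X$. It has the following properties.
\begin{enumerate}
\item $\fh^X$ is a Markov process, and $\fh^X_t-\fh^X_t(0)$ has the law of $B$ for all $t$.
\item For real $\lambda\ne0$, the process $\fh^{\lambda^3X}$ has the law of $(t,x)\mapsto\lambda\fh^X_t(x/\lambda^2)$.
\item For $s<t$, the variable $Y:=\fh^X_t(0)-\fh^X_s(0)$ is centered and, for $q\ge2$,
\[
\E Y^2\ge c\,|X(t)-X(s)|^{2/3},\qquad \E|Y|^q\le C_{p,q}\|X\|_{p,[s,t]}^{q/3}.
\]
\item If $\min_{[s,t]}X<X(t)<\max_{[s,t]}X$, then $\E(\pm Y-y)_+\ge e^{-Cy^{3/2}}$ for both signs and all $y\ge1$, with $C=C(X,s,t)$. In particular, $Y$ is neither Gaussian nor a multiple of the height of the stationary KPZ fixed point.
\end{enumerate}
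\end{theorem}

The theorem rests on an estimate for particle systems. A height function is a map $h\colon\Z\to\Z$ with $h(0)$ even and $\sigma_x:=h(x)-h(x-1)\in\{\pm1\}$. We read $\sigma_x=1$ as a particle at $x$. Let $r,l\ge0$ be measurable and locally bounded. At time $t$, each local maximum of $h$ decreases by $2$ at rate $r(t)$, and each local minimum increases by $2$ at rate $l(t)$. These moves are particle jumps to the right and to the left. We start from $h_0(0)=0$ and from the uniform product law $\mu$ for $\sigma$, which is invariant. Put
\[
V(t):=\int_0^t(r+l),\qquad X(t):=\int_0^t(r-l),\qquad W(t):=V(t)+\|X\|_{p,[0,t]}^{4/3}.
\]
Let $Z_t$ be the position of a second class particle started at the origin.

\begin{theorem}[Exclusion with arbitrary time-dependent rates]\label{thm:lattice}
Let $1\le p<4/3$. There are $c,C>0$, depending only on $p$, such that whenever $V(t)\ge1$,
\begin{gather}
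\E Z_t^2\le C\,W(t),\label{eq:Z}\\
c\Big(|X(t)|^{2/3}+\frac{V(t)}{\sqrt{W(t)}}\Big)\le\Var h_t(0)\le C\sqrt{W(t)}.\label{eq:var}
\end{gather}
For $p>4/3$, there is no constant $C$ such that~\eqref{eq:Z} holds for all rates.
\end{theorem}

For constant rates, \eqref{eq:var} gives the known orders $t^{1/2}$ and $t^{2/3}$~\cite{BS10}. A random field with long memory produces all the exponents in between.

\begin{corollary}[Fractional KPZ fixed points]\label{cor:fbm}
Let $\beta^H$ be a fractional Brownian motion with Hurst index $H\in(0,1)$, and let $X$ be its linear interpolation at integer times.
\begin{enumerate}
\item For $\tasep$ in the field $X'$, that is, for $r=(X')_+$ and $l=(X')_-$,
\[
\frac{\log\Var(h_n(0)\mid X)}{2\log n}\longrightarrow\max\Big\{\frac H3,\frac14\Big\}\qquad\text{in probability.}
\]
\item If $H>3/4$, then $n^{-H/3}\fh^X_{nt}(n^{2H/3}x)$ converges in law, locally uniformly in $(t,x)$, to $\fh^{\beta^H}_t(x)$. For every $\lambda>0$, the law of the limit is invariant under the map sending $\fh$ to $\lambda^{-1}\fh_{\lambda^{3/H}t}(\lambda^2x)$.
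\end{enumerate}
\end{corollary}

Thus 1:2:3 scaling is replaced by $1{:}2{:}\frac3H$ scaling. By Theorem~\ref{thm:main}(iv), the limit is non-Gaussian and differs from the KPZ fixed point even after conditioning on the field.

Let us state the limits of these results. The process $\fh^X$ is a limit of $\tasep$ when the runs between reversals are long enough (Remark~\ref{rem:tasep}). For runs of fixed length, as in Corollary~\ref{cor:fbm}(i), we obtain the exponent but do not identify the limit law. Our initial conditions may be any continuous function on a compact interval, but are Brownian at infinity. Finally, we prove that $4/3$ is optimal in Theorem~\ref{thm:lattice}, whereas in Theorem~\ref{thm:main} we only expect it to be.

\medskip
Our first tool is a comparison principle. Fluctuations increase in the convex order if one adds symmetric jumps, or if one inserts a run to the right and an equal run to the left. Interpolating in the symmetric part of the generator is an idea of Quastel and Sarkar~\cite{QS23}. In~\cite{GGP26}, following drafts made public by Gubinelli, the resulting mixed Dirichlet form is bounded from above by a correlation inequality that relies on the polymer structure. That structure is lost when the drift changes sign. We use only the sign of the mixed form, which survives. It makes the approximations $\fh^{X^\pi}$ monotone under refinement of $\pi$.

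The main difficulty is then to show that they do not blow up. By comparison, we may add symmetric jumps until the system is weakly asymmetric. The forward--backward martingale method~\cite{LZ88,GJ13} bounds the integral of the current against a bounded function of time, but we must integrate it against $dX$, which is a distribution in the limit. Integrating by parts in time gains regularity, at the price of an observable of one degree higher. This leads to an infinite hierarchy of bounds. We show that its constants satisfy a \emph{sublinear} recursion, and this closes the hierarchy.

\subsection{Outline of the article}

Section~\ref{sec:comp} contains the comparison principle. In~\S\ref{sec:bounds} we state the key estimate, Proposition~\ref{prop:key}, and deduce Theorem~\ref{thm:lattice}. In~\S\ref{sec:limit} we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:fbm}. The key estimate is proved in~\S\ref{sec:key}.

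\section{Exclusion dynamics and comparison}\label{sec:comp}

We collect standard identities in~\S\ref{sub:gen} and prove the comparison principle in~\S\ref{sub:comp}.

\subsection{The generator}\label{sub:gen}

Let $\nabla_xF$ be the change in $F$ when $\sigma_x$ and $\sigma_{x+1}$ are exchanged, all heights other than $h(x)$ being fixed. The generator at time $t$ is $V'(t)S+X'(t)A$, where
\[
S:=\frac12\sum_x\nabla_x,\qquad A:=\frac14\sum_x(\sigma_x-\sigma_{x+1})\nabla_x.
\]
In particular,
\begin{equation}\label{eq:drift}
S\,h(x)=\tfrac12(\sigma_{x+1}-\sigma_x),\qquad A\,h(x)=\tfrac12\sigma_x\sigma_{x+1}-\tfrac12.
\end{equation}
We set $\bar h_t:=h_t+X(t)/2$ and $J_t(x):=\bar h_t(x)-h_0(x)$, so that $\E J_t(x)=0$.

In $L^2(\mu)$, the operator $S$ is symmetric and $A$ is antisymmetric. Expand a function as $f=\sum_\Lambda f(\Lambda)\prod_{x\in\Lambda}\sigma_x$ over finite sets $\Lambda$, and call $|\Lambda|$ the degree. Then $S$ preserves the degree, and
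\begin{equation}\label{eq:D}
D(f):=\langle f,-Sf\rangle=\frac14\sum_x\E(\nabla_xf)^2=\frac12\sum_{\Lambda\sim\Lambda'}\big(f(\Lambda)-f(\Lambda')\big)^2.
\end{equation}
The last sum runs over unordered pairs of sets related by a \emph{move}, that is, by displacing one point by one site. A direct computation, as in~\cite{LQSY04}, gives $A=A_+-A_+^*$, where $A_+$ raises the degree by one and
\begin{equation}\label{eq:Aplus}
\langle g,A_+f\rangle=\frac12\sum_x\sum_{\Lambda\not\ni x,x+1}g(\Lambda\cup\{x,x+1\})\big(f(\Lambda\cup\{x\})-f(\Lambda\cup\{x+1\})\big).
\end{equation}

The basic coupling preserves the pointwise order of height functions. It also shows that $\E[\sigma_x(t)\sigma_0(0)]=\P(Z_t=x)$. Let $\kappa(x):=\Cov(J_t(0),J_t(x))$. Since $\sigma_x(t)-\sigma_x(0)=J_t(x)-J_t(x-1)$,
\[
2\kappa(x)-\kappa(x-1)-\kappa(x+1)=2\cdot\mathbf 1_{x=0}-\P(Z_t=x)-\P(Z_t=-x).
\]
For fixed $t$ all terms decay exponentially in $x$, by finite speed of propagation. Multiplying by $x^2$ and summing gives
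\begin{equation}\label{eq:GK}
\E Z_t^2=\sum_x\Cov(J_t(0),J_t(x)).
\end{equation}

\subsection{The comparison principle}\label{sub:comp}

A \emph{monotone observable} is a nondecreasing function $\Phi$ of finitely many heights such that $\Phi(h+c)=\Phi(h)+c$ for $c\in\R$. Examples are weighted averages of heights and $\max_i(h(x_i)-a_i)$. A right (left) \emph{run} of length $a$ is a time interval of length $a$ on which $(r,l)=(1,0)$ (respectively $(0,1)$).

\begin{proposition}[Comparison]\label{prop:comp}
Let $\Phi,\Psi$ be monotone observables and let $\theta\ge0$ be convex. Given rates on a finite time interval, let $\bar h_{\rm end}$ be the final centered height. Then $\E\,\theta(\Phi(\bar h_{\rm end})-\Psi(h_0))$ does not decrease under either of the following operations:
\begin{enumerate}
\item adding the same bounded nonnegative function to $r$ and to $l$;
\item inserting, at any time, a right run and a left run of equal length, in either order.
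\end{enumerate}
\end{proposition}

\begin{proof}
Neither operation changes the final value of $X$, so we may ignore the centering. By monotone convergence we may take $\theta$ Lipschitz. By finite speed of propagation, it then suffices to treat the dynamics in which $\sigma$ is $L$-periodic and flips are made simultaneously on $x+L\Z$, for all large $L$. The number of flips is dominated by a Poisson variable, so the sums below converge absolutely.

A period contains as many local maxima as local minima. Hence, as a matrix indexed by height functions, $S$ is symmetric and $A$ is antisymmetric. If $K$ is the transition matrix for some rates, it follows that $K^\top$ is the transition matrix obtained by reversing time and exchanging $r$ with $l$. Thus both $K$ and $K^\top$ admit order-preserving couplings.

The function $U(h,g):=\theta(\Phi(g)-\Psi(h))$ is invariant under common vertical shifts. By convexity,
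\begin{equation}\label{eq:submod}
U(h,g^+)+U(h^+,g)-U(h,g)-U(h^+,g^+)\ge0\qquad\text{if }h\le h^+,\ g\le g^+.
\end{equation}
The expectation in question is $\mathcal E(K)$, where $\mathcal E$ is the linear functional
\[
\mathcal E(K):=2^{-L}\sum_{h\colon h(0)=0}\ \sum_gK(h,g)U(h,g).
\]
We claim that $\mathcal E(K_1SK_2)\ge0$ for any two transition matrices $K_1,K_2$. Set
\[
\tilde U(h,g):=\sum_{h',g'}K_1^\top(h,h')K_2(g,g')U(h',g').
\]
Using independent order-preserving couplings in the two variables, we see that $\tilde U$ satisfies~\eqref{eq:submod}. All matrices commute with vertical shifts, so the normalization $h(0)=0$ can be imposed on any one of the summation variables. Therefore
\[
\mathcal E(K_1SK_2)=2^{-L-1}\sum\big[\tilde U(h,h^+)+\tilde U(h^+,h)-\tilde U(h,h)-\tilde U(h^+,h^+)\big]\ge0,
\]
where the sum is over pairs $h\le h^+$ that differ by one flip, modulo vertical shifts.

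For (i), suppose that adding the function $v$ changes the matrices $K_{s,t}$ into $K'_{s,t}$. Then
\[
K'_{0,t}-K_{0,t}=2\int_0^tv(s)K'_{0,s}SK_{s,t}\,ds,
\]
and the claim applies. For (ii), it applies to
\[
\frac d{da}K_1e^{a(S\pm A)}e^{a(S\mp A)}K_2=2K_1e^{a(S\pm A)}\,S\,e^{a(S\mp A)}K_2.\qedhere
\]
\end{proof}

\section{Fluctuation bounds}\label{sec:bounds}

In this section we deduce Theorem~\ref{thm:lattice} from the next estimate, whose proof is postponed to~\S\ref{sec:key}. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable.

\begin{proposition}[Key estimate]\label{prop:key}
Let $1\le p<4/3$, $q\ge2$ and $w\ge\max\{1,W(t)\}$. For every finitely supported $\varphi\colon\Z\to[0,\infty)$,
\[
\Big\|\sum_x\varphi(x)J_t(x)\Big\|_q\le C_{p,q}\sqrt w\,\|\varphi\|_{\ell^2}.
\]
\end{proposition}

\subsection{Upper and lower bounds}

Take $\varphi=\mathbf 1_{[1,n]}$, let $n\to\infty$ and use~\eqref{eq:GK}. This gives $\E Z_t^2\le Cw$, and hence~\eqref{eq:Z}. At each time the height is a simple random walk in space, so $J_t(0)$ differs from $n^{-1}\sum_{x=1}^nJ_t(x)$ by $O(\sqrt n)$ in $L^q$. The choice $n=\lceil\sqrt w\rceil$ yields
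\begin{equation}\label{eq:moment}
\|J_t(0)\|_q\le C_{p,q}\,w^{1/4},
\end{equation}
which contains the upper bound in~\eqref{eq:var}.

For the lower bound, let $u_s(h):=\E[h_t(0)\mid h_s=h]$. Let $\delta_xu_s$ be the increase in $u_s$ when a local minimum at $x$ is flipped, viewed as a function of the spins other than $\sigma_x,\sigma_{x+1}$. Raising $h_s$ by $2$ on $[x,\infty)$ adds a second class particle at $x$. This raises $h_t(0)$ by $2\cdot\mathbf 1\{x+Z_{s,t}\le0\}$, where $Z_{s,t}$ is the displacement of that particle during $[s,t]$. Subtracting the same identity at $x+1$ and averaging over $\mu$, we get $\E\,\delta_xu_s=2\P(Z_{s,t}=-x)$. The quadratic variation of the martingale $u_s(h_s)$ now gives
\[
\Var h_t(0)\ge\int_0^t\frac14\sum_x\E(\delta_xu_s)^2\,dV(s)\ge\int_0^t\sum_x\P(Z_{s,t}=x)^2\,dV(s).
\]
Proposition~\ref{prop:key} on $[s,t]$ shows that $\E Z_{s,t}^2\le CW(t)$. By the Chebyshev and Cauchy--Schwarz inequalities, the last sum is at least $c/\sqrt{W(t)}$. This proves the bound $cV/\sqrt W$.

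Since $V\ge1$ and $W\le V+V^{4/3}$, that bound dominates $c|X(t)|^{2/3}$ if $|X(t)|\le1$. Suppose then that $|X(t)|>1$. By approximation in $L^1$ we may assume that the rates are step functions. Proposition~\ref{prop:comp}(i) lets us subtract $\min\{r,l\}$ from both rates, which leaves, after a time change, a sequence of runs. Part (ii) lets us cancel opposite runs until a single run of length $|X(t)|$ remains. For a single run the variance is at least $c|X(t)|^{2/3}$, by~\cite{BS10}. This proves~\eqref{eq:var}.

\subsection{Optimality of the threshold}

Let $p>4/3$, and take $N$ alternating runs of length $a$, with total duration $T=Na$. Then $\|X\|_{p,[0,T]}=N^{1/p}a$, so $W(T)/T\to1$ as $N\to\infty$. To finish the proof of Theorem~\ref{thm:lattice}, it suffices to show that $\E Z_T^2/T\to\infty$ as $a\to\infty$, uniformly in $N$.

We work with the $L$-periodic dynamics and set $\mathcal J_t:=L^{-1/2}\sum_{x=1}^LJ_t(x)$. By~\eqref{eq:GK} and finite speed of propagation, $\Var\mathcal J_T\to\E Z_T^2$ as $L\to\infty$. The function $g_t(\sigma):=\E[\mathcal J_T-\mathcal J_t\mid\sigma(t)=\sigma]$ solves, on each run,
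\begin{equation}\label{eq:back}
\partial_tg_t+Sg_t\pm(Ag_t+j)=0,\qquad j:=\tfrac12L^{-1/2}\sum_x\sigma_x\sigma_{x+1}.
\end{equation}
In the expected quadratic variation of the martingale $\mathcal J_t+g_t$, the cross term vanishes because $S\sum_xh(x)=0$. Hence $\Var\mathcal J_T\ge2\int_0^TD(g_t)\,dt$.

Fix $\delta>0$. Choose a finitely supported $\phi$ on $\{1,2,\dots\}$ such that, with $\phi'(y):=\phi(y+1)-\phi(y)$,
\[
\phi(1)=1,\qquad\sum_y\phi(y)=0,\qquad\sum_yy\,\phi'(y)^2\le\delta^2.
\]
For example, take $(1-\log y/\log M)_+$ with $M$ large, and subtract a tent function of the same mass supported on $[M',2M']$, with $M'$ much larger. Let
\[
G:=L^{-1/2}\sum_{x,y}\phi(y)\sigma_x\sigma_{x+y}.
\]
For large $L$ we have $\langle j,G\rangle=1/2$ and $D(G)\le\delta^2$. Since $\sum\phi=0$, \eqref{eq:D} gives $|\langle g,G\rangle|\le C_\phi D(g)^{1/2}$ for all $g$.

The function $A_+^*G$ is a multiple of $\sum_x\sigma_x$, and it vanishes because $A_+\sum_x\sigma_x=0$. So, by~\eqref{eq:Aplus},
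\[
\langle g,AG\rangle=\tfrac12L^{-1/2}\sum_{x,y}\phi'(y)\big[g(\{x,x+1,x+y+1\})-g(\{x,x+y,x+y+1\})\big].
\]
The two sets are joined by $y-1$ moves of the middle point, and different pairs $(x,y)$ use different moves. By Cauchy--Schwarz, $|\langle g,AG\rangle|\le\delta D(g)^{1/2}$.

Now pair~\eqref{eq:back} with $G$, and integrate over one run against a tent function vanishing at its ends. We obtain
\[
1\le C\Big(\delta+\frac{C_\phi}a\Big)\Big(\frac1a\int_{\rm run}D(g_t)\,dt\Big)^{1/2}.
\]
Summing over the runs gives $\E Z_T^2/T\ge c(\delta+C_\phi/a)^{-2}$. As $\delta$ is arbitrary, the proof is complete.\qed

\section{The KPZ fixed point driven by a rough signal}\label{sec:limit}

In~\S\ref{sub:poly} we transfer the lattice estimates to piecewise linear drivers, with constants independent of the number of pieces. In~\S\ref{sub:conv} we pass to the limit.

We use two known facts. For a height function $h$, write $h^\eps(x):=\eps^{1/2}h(2x/\eps)$, with linear interpolation.
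\begin{itemize}
\item[(F1)] \cite{MQR21,NQR20,DV21} Suppose that deterministic initial data $h_0^\eps$ converge locally uniformly to $\fh$, and that $|h_0^\eps(x)|\le C(1+|x|)$. After a right run of length $2a\eps^{-3/2}$, the function $\bar h^\eps$ converges in law, locally uniformly, to a sample of $P_a(\fh,\cdot)$. By reflection, a left run gives $P_{-a}$.
\item[(F2)] \cite{DOV22,RRV11} $\cL(0,0;0,a)$ has the law of $a^{1/3}\zeta$, where $\zeta$ is a GUE Tracy--Widom variable. As $y\to\infty$, $\log\P(\zeta>y)\sim-\frac43y^{3/2}$ and $\log\P(\zeta<-y)\sim-y^3/12$.
\end{itemize}

\subsection{Piecewise linear drivers}\label{sub:poly}

Let $X$ be piecewise linear, and consider the exclusion process with rates $2\eps^{-3/2}(X')_\pm$. At each time its profile is a random walk up to a shift, so the constant in the growth condition of (F1) is tight. Apply (F1) on successive pieces, using the Skorokhod representation. We find that $\bar h^\eps$ converges to $\fh^X$, jointly at any finite set of times. In particular, $\fh^X_t-\fh^X_t(0)$ has the law of $B$.

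For this exclusion process $V=O(\eps^{-3/2})$, whereas the second term of $W$ is of order $\eps^{-2}$. So $V$ disappears from~\eqref{eq:moment} in the limit, and
\begin{equation}\label{eq:contmoment}
\|\fh^X_t(x)-\fh^X_s(x)\|_q\le C_{p,q}\|X\|_{p,[s,t]}^{1/3}.
\end{equation}
By uniform integrability these increments are centered, and Proposition~\ref{prop:comp}(ii) passes to the limit.

To state the latter, let $\mathbf x=(x_0,\dots,x_k)$ be a real sequence. Let $\fh_{\rm end}$ be obtained from $B$ by applying the kernels $P_{x_i-x_{i-1}}$ in order. For convex $\theta\ge0$ of polynomial growth and monotone observables $\Phi,\Psi$, set
\[
Q(\mathbf x):=\E\,\theta\big(\Phi(\fh_{\rm end})-\Psi(B)\big).
\]
Inserting a value between two consecutive entries of $\mathbf x$ either changes nothing or inserts two opposite runs of equal length. Hence
\begin{equation}\label{eq:refine}
Q(\mathbf x)\le Q(\mathbf x')\quad\text{if $\mathbf x$ is a subsequence of $\mathbf x'$ with the same endpoints.}
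\end{equation}

Let $\fm$ be the distribution of $c+B$ when $c$ is given Lebesgue measure. The maps~\eqref{eq:supinf} commute with the addition of constants, so $\fm$ is invariant. The transition operators $T^X_{s,t}$ of $\fh^X$ are therefore contractions of $L^2(\fm)$. Let $\mathcal C$ be the set of functions $F(\fh)=f(\fh(y_1),\dots,\fh(y_k))$ with $f$ Lipschitz and compactly supported. It is dense in $L^2(\fm)$.

\begin{proposition}[Compactness]\label{prop:compact}
Fix $F\in\mathcal C$ and $K<\infty$. The functions $T^X_{s,t}F$, for piecewise linear $X$ with $\|X\|_{p,[s,t]}\le K$, form a relatively compact subset of $L^2(\fm)$.
\end{proposition}

\begin{proof}
Write $u=T^X_{s,t}F$. These functions are uniformly bounded. They are also uniformly Lipschitz for the supremum norm, since the maps~\eqref{eq:supinf} are contractions for that norm. By~\eqref{eq:contmoment} and the compact support of $f$, the integral of $u^2$ over $\{|c|>M\}$ tends to zero uniformly as $M\to\infty$.

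Let $R\ge1+4\max|y_i|$. Let $B^R$ agree with $B$ on $[-R,R]$ and have independent increments outside. We claim that
\begin{equation}\label{eq:local}
\E\big|u(c+B)-u(c+B^R)\big|^2\le C_FK^{4/3}/R.
\end{equation}
Consider the lattice version of $u$. Changing the spin at a site $y$ with $|y|\ge2R/\eps$, while keeping $h(0)$ fixed, creates one second class particle. The observed heights change by at most $2\eps^{1/2}$, and only if this particle travels a distance at least $|y|/2$. By the Efron--Stein inequality, the lattice version of the left side of~\eqref{eq:local} is at most
\[
C_F\,\eps\sum_{|y|\ge2R/\eps}\P\big(|Z_{s,t}|\ge|y|/2\big)\le C_F\,\eps^2\,\E Z_{s,t}^2/R.
\]
The claim follows from~\eqref{eq:Z}, (F1) and Fatou's lemma.

Up to a uniformly small error, we may thus restrict to $|c|\le M$ and replace $u$ by its conditional expectation given $\fh|_{[-R,R]}$. These conditional expectations are uniformly bounded and uniformly Lipschitz on $C[-R,R]$. The Arzel\`a--Ascoli theorem, applied on compact sets of nearly full measure, completes the proof.
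\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:conv}

Write $\fh^\pi$ and $T^\pi_{s,t}$ for the process and operators driven by $X^\pi$.

\medskip\noindent\textbf{Step 1}: \emph{tightness.}
The function $v(t):=\|X\|_{p,[0,t]}^p$ is continuous~\cite[Ch.~5]{FV10}, and $|X(t)-X(s)|^p\le v(t)-v(s)$. Split an interval $[s,t]$ at its first and last partition points. This gives $|X^\pi(t)-X^\pi(s)|\le3(v^\pi(t)-v^\pi(s))^{1/p}$, and so
\[
\|X^\pi\|_{p,[s,t]}\le3\big(v^\pi(t)-v^\pi(s)\big)^{1/p}.
\]
The spatial increments are Brownian. By~\eqref{eq:contmoment} with large $q$, Kolmogorov's criterion gives tightness when time is measured by the clock $t+v^\pi(t)$. These clocks converge uniformly to a continuous function. Hence $(\fh^\pi)$ is tight along any sequence of partitions with vanishing mesh.

\medskip\noindent\textbf{Step 2}: \emph{two times.}
Fix $s<t$ and monotone observables $\Phi,\Psi$, and take $\theta(y)=(-y)_+$. We claim that
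\begin{equation}\label{eq:sup}
Q^\pi:=\E\big(\Psi(\fh^\pi_s)-\Phi(\fh^\pi_t)\big)_+\longrightarrow Q^*:=\sup_{s=t_0<\dots<t_k=t}Q\big(X(t_0),\dots,X(t_k)\big).
\end{equation}
The supremum is finite by~\eqref{eq:contmoment}.

By~\eqref{eq:contmoment} and the semigroup property, $a\mapsto P_a$ is strongly continuous on $L^2(\fm)$. Together with the moment bounds, this shows that $Q$ is continuous on $\R^{k+1}$ for each $k$. By~\eqref{eq:refine}, $Q^\pi\ge Q(X^\pi(t_0),\dots,X^\pi(t_k))$ for any times $t_i$ as in~\eqref{eq:sup}. Hence $\liminf Q^\pi\ge Q^*$.

Conversely, let $\mathbf x^\pi$ list the values of $X$ at the points of $\pi\cap(s,t)$. Both $Q^\pi$ and $Q(X(s),\mathbf x^\pi,X(t))$ are obtained from $Q(\mathbf x^\pi)$ by adding a first and a last run of vanishing length. By~\eqref{eq:contmoment} they differ by $o(1)$. The second is at most $Q^*$, and~\eqref{eq:sup} follows.

Now take $\Phi(\fh)=\max_i(\fh(x_i)-a_i)$ and $\Psi(\fh)=\min_j(\fh(y_j)-b_j)$. For every limit point $\fh$,
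\[
Q^*=\int_\R\P\big(c+\fh_t(x_i)\le a_i\text{ and }c+\fh_s(y_j)\ge b_j\text{ for all }i,j\big)\,dc.
\]
The subsets of $C(\R)^2$ appearing here are closed under intersection, generate the Borel $\sigma$-field, and include a sequence increasing to the whole space. So these finite numbers determine the measure $\int\mathrm{Law}(c+\fh_s,c+\fh_t)\,dc$. It follows that $\langle G,T^\pi_{s,t}F\rangle$ converges for all $F,G\in\mathcal C$. By Proposition~\ref{prop:compact}, $T^\pi_{s,t}$ converges \emph{strongly} on $L^2(\fm)$ to an operator $T_{s,t}$ that depends only on $X$.

\medskip\noindent\textbf{Step 3}: \emph{several times.}
Strong convergence of uniformly bounded operators passes to products. For every limit point $\fh$, times $0=t_0<\dots<t_k$ and $F_i\in\mathcal C$, we get
\[
\int_\R\E\prod_{i=0}^kF_i(c+\fh_{t_i})\,dc=\big\langle F_0,\,T_{t_0,t_1}F_1\cdots T_{t_{k-1},t_k}F_k\big\rangle,
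\]
where the intermediate $F_i$ act by multiplication. Since $\fh_0(0)=0$, these numbers determine the law of $\fh$. This proves convergence.

The operator $T_{s,t}$ is given by a Markov kernel that commutes with the addition of constants, namely the conditional law of $\fh_t-\fh_s(0)$ given $\fh_s-\fh_s(0)$. The last display identifies $\fh$ as the Markov process with these kernels. This proves (i).

\medskip\noindent\textbf{Step 4}: \emph{the remaining properties.}
For piecewise linear drivers, (ii) follows from~\eqref{eq:supinf} and the scale invariance of $\cL$. It passes to the limit. The upper bound in (iii) follows from~\eqref{eq:contmoment}, along partitions containing $s$ and $t$. The lower bound follows from~\eqref{eq:refine} with $\mathbf x=(X(s),X(t))$ and scaling.

For (iv), pick $t'\in[s,t]$ with $a:=X(t)-X(t')>0$, and use~\eqref{eq:refine} with $\mathbf x=(X(s),X(t'),X(t))$. Choosing $y=0$ in~\eqref{eq:supinf} shows that the last run increases the height at the origin by at least $a^{1/3}\zeta$, with $\zeta$ independent of the first run. The increment during the first run is centered. Jensen's inequality and (F2) give
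\[
\E(Y-y)_+\ge\E(a^{1/3}\zeta-y)_+\ge e^{-Cy^{3/2}}.
\]
The other tail is symmetric. These bounds exclude a Gaussian law. They also exclude the stationary KPZ fixed point, whose height dominates a multiple of $\zeta$ and so has lower tail at most $Ce^{-cy^3}$.\qed

\begin{remark}\label{rem:tasep}
By~\S\ref{sub:poly}, for any partitions $\pi_n$ with vanishing mesh, the rescaled exclusion process with rates $2\eps_n^{-3/2}((X^{\pi_n})')_\pm$ converges to $\fh^X$ in finite-dimensional distributions, provided that $\eps_n\to0$ fast enough.

The convergence in Theorem~\ref{thm:main} persists if the initial law has a density with respect to that of $B$, since the density can be approximated in $L^1$ by bounded continuous functions. As the maps~\eqref{eq:supinf} are contractions, it extends to initial conditions that can be coupled with such laws at arbitrarily small uniform distance. This covers any continuous function on $[-R,R]$, continued by independent Brownian motions: subtract its value at $0$ and condition $B$ to stay in a thin tube around it.
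\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:fbm}]
For $p'>1/H$, the path $\beta^H$ has finite $p'$-variation on compact intervals. By self-similarity, $\|X\|_{p',[0,n]}\le\|\beta^H\|_{p',[0,n]}=O(n^H)$ in probability. Moreover, $n^{-H}X(n)$ is a fixed Gaussian variable in law, and $V(n)/n$ converges to a positive constant by the ergodic theorem.

If $H>3/4$, take $p\in(1/H,4/3)$. Both sides of~\eqref{eq:var} are then of order $n^{2H/3}$. If $H\le3/4$, H\"older's inequality gives
\[
\|X\|_{p,[0,n]}^p\le\max\big\{V(n),\|X\|_{p',[0,n]}^{p'}\big\}\qquad\text{for }p<4/3,\ p'>1/H.
\]
Taking $p$ close to $4/3$ and $p'$ close to $1/H$, we get $W(n)=O(n^{1+\delta})$ for any given $\delta>0$. Now~\eqref{eq:var} proves (i).

For (ii), $n^{-H}X(n\,\cdot)$ has the law of the interpolation of $\beta^H$ with mesh $1/n$. By Theorem~\ref{thm:main}(ii), the rescaled process is driven by this interpolation. Apply Theorem~\ref{thm:main} conditionally on $\beta^H$, on each compact time interval. The scale invariance follows from that of $\beta^H$ and Theorem~\ref{thm:main}(ii).
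\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:key}

We reduce to a weakly asymmetric process in~\S\ref{sub:reduce} and estimate its generator in~\S\ref{sub:op}. We close the hierarchy of bounds in~\S\ref{sub:rec}.

\subsection{Reduction to weak asymmetry}\label{sub:reduce}

Put $\gamma:=1/p>3/4$, $\tau:=2w$ and $v(s):=\|X\|_{p,[0,s]}^p$. If $v(t)=0$, use $v(s):=s$ instead. The function $v$ is Lipschitz on $[0,t]$, because the rates are bounded there. We may normalize $\sum\varphi=1$, so that $\sum\varphi(x)h(x)$ is a monotone observable. By Proposition~\ref{prop:comp}(i), it suffices to prove the bound after increasing $V$ to
\[
\tilde V(s):=V(s)+(\tau-V(t))\,v(s)/v(t).
\]
Since $\tau-V(t)\ge\tau/2$ and $\|X\|_{p,[0,t]}\le\tau^{3/4}$,
\[
|X(s')-X(s)|\le2\tau^{3/4}\big((\tilde V(s')-\tilde V(s))/\tau\big)^\gamma\qquad\text{for }s<s'.
\]
Use $\tilde V/\tau$ as the new time. We obtain a process on $[0,1]$ with generator $\cS+\xi'(t)\cA$, where
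\begin{equation}\label{eq:xi}
\cS:=\tau S,\qquad\cA:=\tau^{3/4}A,\qquad|\xi'|\le\tau^{1/4},\qquad|\xi(t)-\xi(s)|\le2|t-s|^\gamma.
\end{equation}

Let $\cP_n\subset L^2(\mu)$ be the closed space of functions of degree at most $n$, and set $|f|_a:=\|(1-\cS)^{a/2}f\|_2$. On $\cP_n$ we have $0\le-\cS\le2n\tau$, as well as Bonami's inequality $\|f\|_q\le(q-1)^{n/2}\|f\|_2$~\cite[Ch.~9]{OD14}. From now on, $C_n$ denotes constants that are independent of $\tau$ and $\xi$ and satisfy $C_n\le e^{C(n+1)^2}$.

\subsection{Operator and martingale estimates}\label{sub:op}

The following is a lattice version of bounds for the Burgers generator from~\cite{GP20}.

\begin{proposition}\label{prop:A}
Fix $a\in(1/2,1)$. For $f\in\cP_n$ and $\varphi\in\ell^2(\Z)$,
\[
|\cA f|_{-a}\le C_n|f|_{3/2-a},\qquad\Big|\sum_x\varphi(x)\sigma_x\sigma_{x+1}\Big|_{-a}\le C\tau^{-1/4}\|\varphi\|_{\ell^2}.
\]
\end{proposition}

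\begin{proof}
Let $a':=3/2-a$, which also lies in $(1/2,1)$. Recall that $A=A_+-A_+^*$. As the roles of $a$ and $a'$ can be exchanged, the first bound follows if we show that
\begin{equation}\label{eq:bilinear}
|\langle g,A_+f\rangle|\le C_n\tau^{-3/4}|g|_a|f|_{a'}
\end{equation}
for $f$ and $g$ of pure degrees $n\ge1$ and $n+1$.

We first extend the coefficients of $f$ to $\Z^n$. Given a point of $\Z^n$, sort its coordinates as $x_1\le\dots\le x_n$. Put $z_1:=x_1$ and $z_i:=\max\{x_i,z_{i-1}+1\}$, and let $\tilde f$ take the value $f(\{z_1,\dots,z_n\})$ at that point. Since $0\le z_i-x_i<n$, each set has at most $C_n$ preimages. Increasing one coordinate by $1$ increases each $z_i$ by $0$ or $1$. The two resulting sets are therefore joined by at most $n$ moves, and each move is used by at most $C_n$ such pairs.

Let $\hat f$ be the Fourier transform of $\tilde f$, and write $\langle k\rangle:=(1+\tau|k|^2)^{1/2}$ on the torus $[-\pi,\pi]^d$, in any dimension $d$. By~\eqref{eq:D} and the previous paragraph,
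\begin{equation}\label{eq:ext}
\|\langle k\rangle^b\hat f\|_{L^2}\le C_n|f|_b
\end{equation}
for $b=0$ and $b=1$. By interpolation, this holds for $b\in[0,1]$. Define $\tilde g$ and $\hat g$ in the same way.

By~\eqref{eq:Aplus}, $2(n-1)!\,\langle g,A_+f\rangle$ is the sum of
\[
\tilde g(x,x+1,y)\big(\tilde f(x,y)-\tilde f(x+1,y)\big)
\]
over $y\in\Z^{n-1}$ with distinct entries, and over $x$ such that no entry of $y$ equals $x$ or $x+1$.

Drop the restriction on $x$ for the moment. For fixed $y$, use Plancherel's formula in the other variables. Since $a>1/2$,
\begin{equation}\label{eq:trace}
\int\langle(k_1,k-k_1)\rangle^{-2a}\,dk_1\le C\tau^{-1/2}\langle k\rangle^{1-2a}.
\end{equation}
Also $|1-e^{ik}|\le\tau^{-1/2}\langle k\rangle$. Apply Cauchy--Schwarz in $k_1$, then in $k$, then in $y$. The unrestricted sum is at most
\[
C_n\tau^{-3/4}\|\langle k\rangle^a\hat g\|_{L^2}\|\langle k\rangle^{a'}\hat f\|_{L^2}.
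\]

The terms that we added lie in the $2(n-1)$ families $y_i=x$ and $y_i=x+1$. On each family, three coordinates of $\tilde g$ are tied together. Since $a<1$, we have $\iint\langle(k_1,k_2)\rangle^{-2a}dk_1dk_2\le C\tau^{-a}$. So the $\ell^2$ norm of $\tilde g$ on the family is at most $C_n\tau^{-a/2}\|\langle k\rangle^a\hat g\|_{L^2}$. Since $a'<1$, the full $\ell^2$ norm of the difference of $\tilde f$ is at most $C_n\tau^{-a'/2}\|\langle k\rangle^{a'}\hat f\|_{L^2}$. As $a+a'=3/2$, these bounds and~\eqref{eq:ext} prove~\eqref{eq:bilinear}.

Finally, for $g$ of degree two, \eqref{eq:ext} and~\eqref{eq:trace} give $\sum_xg(\{x,x+1\})^2\le C\tau^{-1/2}|g|_a^2$. The second bound follows by duality.
\end{proof}

For $f\in\cP_n$ and bounded measurable $b$ on $[0,1]$, define
\[
I(b,f):=\int_0^1b(t)f(\sigma(t))\,dt,
\]
and let $M^f$ be the Dynkin martingale of $f$. The operators $\cS$ and $\cA$ are bounded on $\cP_n$, so Dynkin's formula extends from local functions to $\cP_n$.

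\begin{proposition}\label{prop:ito}
For $f\in\cP_n$,
\[
\Big\|\int_0^1b\,dM^f\Big\|_q\le C_n\|b\|_\infty|f|_1,\qquad\|I(b,f)\|_q\le C_n\|b\|_\infty|f|_{-1}.
\]
\end{proposition}

\begin{proof}
Each exchange occurs at rate at most $\tau$, and $\tau\ge1$. The Burkholder--Rosenthal and Minkowski inequalities give
\begin{equation}\label{eq:BR}
\begin{split}
\Big\|\int_0^1b\,dM^f\Big\|_q&\le C\|b\|_\infty\Big[\Big(\tau\sum_x\|\nabla_xf\|_q^2\Big)^{1/2}+\Big(\tau\sum_x\|\nabla_xf\|_q^q\Big)^{1/q}\Big]\\
&\le2C\|b\|_\infty\Big(\tau\sum_x\|\nabla_xf\|_q^2\Big)^{1/2}.
\end{split}
\end{equation}
Bonami's inequality and~\eqref{eq:D} yield the first bound.

For the second, let $g:=(1-\cS)^{-1}f$, so that $f=g-\cS g$ and $|g|_1=|f|_{-1}$. Clearly $\|I(b,g)\|_q\le C_n\|b\|_\infty|g|_0$. The reversed process $\sigma(1-t)$ has generator $\cS-\xi'(1-t)\cA$. Let $\check M^g$ be the Dynkin martingale of $g$ for that process. Adding the two Dynkin formulas cancels $\cA$ and the boundary terms:
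\[
-2I(b,\cS g)=\int_0^1b(t)\,dM^g_t+\int_0^1b(1-t)\,d\check M^g_t.
\]
The first bound applies to both integrals.
\end{proof}

\subsection{The recursion in the degree}\label{sub:rec}

Since $\gamma>3/4$, we can fix
\[
\alpha\in(1-\gamma,\tfrac14),\qquad\nu:=1-2\alpha\in(\tfrac12,1).
\]
This is the only place where the hypothesis $p<4/3$ is needed.

\begin{proposition}\label{prop:rough}
For $f\in\cP_2$ we have $\|I(\xi',f)\|_q\le C|f|_{-\nu}$, with $C$ independent of $\tau$ and $\xi$.
\end{proposition}

\begin{proof}
Let $E_j$ denote averaging over the dyadic intervals of length $2^{-j}$ in $[0,1]$. Let $N_n$ be the smallest constant such that
\begin{equation}\label{eq:Nn}
\|I(b,f)\|_q\le N_n2^{-j\alpha}\|b\|_\infty|f|_{-\nu}\qquad\text{whenever }f\in\cP_n,\ j\ge0,\ E_jb=0.
\end{equation}

Fix such $b$ and $j$, with $\|b\|_\infty=1$. The primitive $\beta(t):=\int_0^tb$ vanishes at $0$ and $1$, and $\|\beta\|_\infty\le2^{-j}$. Integration by parts gives
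\begin{equation}\label{eq:ibp}
-I(b,f)=\int_0^1\beta\,dM^f+I(\beta,\cS f)+I(\beta\xi',\cA f).
\end{equation}
Using $|\xi'|\le\tau^{1/4}$ and the boundedness of $\cS$ and $\cA$ on $\cP_n$, we obtain the crude bound
\begin{equation}\label{eq:crude}
N_n\le C_n\tau^C.
\end{equation}

We now estimate~\eqref{eq:ibp} uniformly in $\tau$. By Proposition~\ref{prop:ito}, its first two terms have norm at most $C_n2^{-j}|f|_1$. For the third, observe that
\[
\int_s^t\beta\,d\xi=\beta(t)(\xi(t)-\xi(s))-\int_s^tb(u)(\xi(u)-\xi(s))\,du.
\]
By~\eqref{eq:xi}, it follows that
\[
\|E_i(\beta\xi')\|_\infty\le4\cdot2^{-j}2^{i(1-\gamma)}\qquad\text{for }i\ge j.
\]
Expand
\[
\beta\xi'=E_j(\beta\xi')+\sum_{i\ge j}(E_{i+1}-E_i)(\beta\xi').
\]
The series converges in $L^1[0,1]$, so $I(\cdot,\cA f)$ may be applied term by term. We use Proposition~\ref{prop:ito} for the first term, and~\eqref{eq:Nn} in degree $n+1$ for the others:
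\[
\|I(\beta\xi',\cA f)\|_q\le C_n2^{-j\gamma}|\cA f|_{-1}+CN_{n+1}2^{-j}\sum_{i\ge j}2^{i(1-\gamma-\alpha)}|\cA f|_{-\nu}.
\]
The series is bounded because $\alpha>1-\gamma$. Proposition~\ref{prop:A}, with $a=3/2-\nu$ and with $a=\nu$, gives $|\cA f|_{-1}\le C_n|f|_\nu$ and $|\cA f|_{-\nu}\le C_n|f|_1$. Altogether,
\begin{equation}\label{eq:low}
\|I(b,f)\|_q\le C_n\big[(1+N_{n+1})2^{-j}|f|_1+2^{-j\gamma}|f|_\nu\big].
\end{equation}

We apply~\eqref{eq:low} only to low frequencies. Let $\rho\in(0,1]$ and $R:=\rho2^{j/2}$. Write $f=f_\le+f_>$, according to whether the spectral value of $(1-\cS)^{1/2}$ is at most $R$ or larger. Both parts lie in $\cP_n$, and
\[
|f_>|_{-1}\le R^{-2\alpha}|f|_{-\nu},\qquad|f_\le|_1\le R^{2-2\alpha}|f|_{-\nu},\qquad|f_\le|_\nu\le R^{2-4\alpha}|f|_{-\nu}.
\]
Use Proposition~\ref{prop:ito} for $f_>$ and~\eqref{eq:low} for $f_\le$. This gives
\[
\|I(b,f)\|_q\le C_n2^{-j\alpha}\big[\rho^{-2\alpha}+(1+N_{n+1})\rho^{2-2\alpha}+2^{j(1-\gamma-\alpha)}\big]|f|_{-\nu}.
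\]
With the choice $\rho^2=(1+N_{n+1})^{-1}$ we arrive at
\[
1+N_n\le C_n(1+N_{n+1})^\alpha.
\]
Iterating $m$ times,
\[
\log(1+N_2)\le C\sum_{i\ge0}\alpha^i(i+3)^2+\alpha^m\log(1+N_{m+2}).
\]
For fixed $\tau$, the last term tends to zero as $m\to\infty$, by~\eqref{eq:crude}. Hence $N_2$ is bounded independently of $\tau$ and $\xi$.

Finally, expand $\xi'=E_0\xi'+\sum_{i\ge0}(E_{i+1}-E_i)\xi'$, where $\|E_i\xi'\|_\infty\le2\cdot2^{i(1-\gamma)}$ by~\eqref{eq:xi}. Proposition~\ref{prop:ito} and~\eqref{eq:Nn} give
\[
\|I(\xi',f)\|_q\le C|f|_{-1}+CN_2\sum_{i\ge0}2^{i(1-\gamma-\alpha)}|f|_{-\nu}\le C|f|_{-\nu}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
After the reduction of~\S\ref{sub:reduce}, \eqref{eq:drift} gives
\[
\sum_x\varphi(x)J_1(x)=M_1+I(1,f_1)+I(\xi',f_2),
\]
where $M$ is a martingale with jumps $\pm2\varphi(x)$, and
\[
f_1:=\frac\tau2\sum_x\varphi(x)(\sigma_{x+1}-\sigma_x),\qquad f_2:=\frac{\tau^{3/4}}2\sum_x\varphi(x)\sigma_x\sigma_{x+1}.
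\]
Each of $\|M_1\|_q$, $|f_1|_{-1}$ and $|f_2|_{-\nu}$ is at most $C\sqrt\tau\,\|\varphi\|_{\ell^2}$, by~\eqref{eq:BR}, \eqref{eq:D} and Proposition~\ref{prop:A} respectively. Propositions~\ref{prop:ito} and~\ref{prop:rough} complete the proof, since $\tau=2w$.
\end{proof}

\begin{thebibliography}{LQSY04}

\bibitem[ACH24]{ACH24} A.~Aggarwal, I.~Corwin, and M.~Hegde. KPZ fixed point convergence of the ASEP and stochastic six-vertex models. arXiv:2412.18117.

\bibitem[BS10]{BS10} M.~Bal\'azs and T.~Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple exclusion process. \emph{Ann. of Math.} 171 (2010).

\bibitem[BLR20]{BLR20} G.~Barraquand, P.~Le Doussal, and A.~Rosso. Stochastic growth in time dependent environments. arXiv:1909.11557.

\bibitem[BLSZ23]{BLSZ23} E.~Bisi, Y.~Liao, A.~Saenz, and N.~Zygouras. Non-intersecting path constructions for TASEP with inhomogeneous rates and the KPZ fixed point. \emph{Comm. Math. Phys.} 402 (2023).

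\bibitem[DOV22]{DOV22} D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem[DV21]{DV21} D.~Dauvergne and B.~Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.

\bibitem[FV10]{FV10} P.~Friz and N.~Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem[GGLS20]{GGLS20} P.~Gassiat, B.~Gess, P.-L.~Lions, and P.~E.~Souganidis. Speed of propagation for Hamilton--Jacobi equations with multiplicative rough time dependence and convex Hamiltonians. arXiv:1805.08477.

\bibitem[GGP26]{GGP26} L.~Gr\"afner, M.~Gubinelli, and N.~Perkowski. The infinitesimal generator of the KPZ fixed point. arXiv:2612.39570.

\bibitem[GJ13]{GJ13} M.~Gubinelli and M.~Jara. Regularization by noise and stochastic Burgers equations. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

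\bibitem[GP20]{GP20} M.~Gubinelli and N.~Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem[HAG93]{HAG93} E.~Hern\'andez-Garc\'ia, T.~Ala-Nissila, and M.~Grant. Interface roughening with a time-varying external driving force. arXiv:cond-mat/9209003.

\bibitem[LQSY04]{LQSY04} C.~Landim, J.~Quastel, M.~Salmhofer, and H.-T.~Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244 (2004).

\bibitem[LZ88]{LZ88} T.~Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158 (1988).

\bibitem[MQR21]{MQR21} K.~Matetski, J.~Quastel, and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021).

\bibitem[MR23]{MR23} K.~Matetski and D.~Remenik. Exact solution of TASEP and variants with inhomogeneous speeds and memory lengths. arXiv:2301.13739.

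\bibitem[NQR20]{NQR20} M.~Nica, J.~Quastel, and D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020).

\bibitem[OD14]{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[QS23]{QS23} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023), and corrigendum.

\bibitem[RRV11]{RRV11} J.~Ram\'irez, B.~Rider, and B.~Vir\'ag. Beta ensembles, stochastic Airy spectrum, and a diffusion. \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[Sou19]{Sou19} P.~E.~Souganidis. Pathwise solutions for fully nonlinear first- and second-order partial differential equations with multiplicative rough time dependence. arXiv:1809.01748.

\end{thebibliography}

\end{document}
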